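\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\kk}{{\bf k}}
\newcommand{\ds}{\dot{s}}
\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\Mbar}{\overline{M}}

\begin{document}
\title[Regular elements in products of conjugacy classes]
{On regular elements in products of conjugacy classes in reductive algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of any
characteristic. We prove that a product of arbitrary conjugacy classes of $G$ contains
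every regular element of its Zariski closure, and that the semisimple parts of its
elements fill, up to conjugacy, exactly one coset of a subtorus. This answers the
existence question in the Deligne--Simpson problem for $G$ when one class is regular
semisimple, and reduces it to the generic case when one class is regular. No condition is
imposed on the eigenvalues.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The main results}
Let $G$ be a connected reductive group over an algebraically closed field $\kk$ of
arbitrary characteristic, and let $C_1,\ldots,C_r$ be conjugacy classes in $G$. Put
\[
M=C_1\times\cdots\times C_r,\qquad \mu(g_1,\ldots,g_r)=g_1\cdots g_r,\qquad
X=\mu(M)=C_1\cdots C_r .
\]
Deciding which elements lie in $X$ is the existence part of the Deligne--Simpson problem.
The set $X$ is in general not closed, so knowing its general elements does not decide the
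question for a given element. An element of $G$ is \emph{regular} if the dimension of its
centralizer equals the rank of $G$. Such an element need not be semisimple.

Choose a maximal torus $T$ and a Borel subgroup $B\supset T$, with Weyl group $W$. Write
$H'$ for the derived group of a group $H$. Let $\Sigma=\Sigma(M)$ be the set of all $t\in T$
that are conjugate to the semisimple part of an element of $X$. For $G=GL_n$, it records
the possible eigenvalues of a product of matrices with given Jordan forms. Our main result
is the following.

\begin{theorem}\label{th-main}
Let $C_1,\ldots,C_r$ be arbitrary conjugacy classes in $G$.

{\rm 1)} Every regular element of $G$ in the Zariski closure of $X$ belongs to $X$.

{\rm 2)} Let $P\supset B$ be minimal among the parabolic subgroups such that every tuple in
$M$ is simultaneously conjugate to a tuple in $P^r$, and let $L\supset T$ be its Levi
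subgroup. Then there is $a\in T$ such that
\[
\Sigma=\bigcup_{w\in W} w\big(a\,(T\cap L')\big).
\]
If $X$ contains one regular element, it contains all the regular elements whose semisimple
parts lie in $\Sigma$.
\end{theorem}

Much is known for $G=GL_n({\mathbb C})$. When the target has distinct eigenvalues,
C.~Simpson \cite{Simpson} solved the problem for generic eigenvalues, and V.~Kostov
determined, for arbitrary eigenvalues, when there is a solution with scalar centralizer
(see \cite[\S1.2]{Kostov}). The eigenvalues of a product of two classes were studied by
F.~Silva \cite{Silva}. W.~Crawley-Boevey \cite{CB2} solved the existence problem with all
the classes, including that of the target, replaced by their closures. For irreducible
solutions see \cite{CS,Shu,Hen}. The last four papers use quivers, and the extension to
reductive groups is posed as a further problem in \cite{Hen}.

For other groups, the results that we know of concern special classes or special targets.
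By theorems of A.~Sourour \cite{Sourour} and of E.~Ellers and N.~Gordeev (see \cite{EG1}),
if $G$ is simple, $C_1$ is regular semisimple and $C_2$ is not central, then $C_1C_2$
contains every regular semisimple element. The point counts in \cite{KNP,GKNW} assume that
all the classes are regular. I.~Simion \cite{Simion} gives sufficient conditions for $X$ to
contain some regular semisimple element.

Theorem \ref{th-main} is proved in \S\ref{sec-proof}, by an argument that is uniform in the
type and the characteristic. We first show, using the Bruhat decomposition, that the
dimension of the set of tuples with product in a given coset of the unipotent radical of
$B$ can jump only along cosets of subtori. We then bound these jumps.

In \S\ref{sec-dense} we make the case $P=G$ explicit. A tuple in $G^r$ is
\emph{irreducible} if no proper parabolic subgroup contains all its entries. Choose
$g_i\in C_i$, and let $(G/P)^{g_i}$ be the fixed point set of $g_i$ in $G/P$.

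\begin{theorem}\label{th-dense}
Let $a\in T$ be such that $X\subset aG'$. The following are equivalent:

{\rm (a)} $\sum_{i=1}^r\codim\,(G/P)^{g_i}>\dim G/P$ for every maximal parabolic subgroup
$P\neq G$;

{\rm (b)} $M$ contains an irreducible tuple;

{\rm (c)} $M$ contains a tuple whose centralizer is finite modulo the center of $G$;

{\rm (d)} $X$ is dense in $aG'$;

{\rm (e)} $X$ contains every regular element of $aG'$.

\noindent
If they hold, then every $g\in X$, with centralizer $G_g$, satisfies
\begin{equation}\label{eq-fiber}
\dim\mu^{-1}(g)\le \dim M-\dim G'+\half(\dim G_g-\dim T),
\end{equation}
and every regular semisimple element of $aG'$ is the product of a tuple as in {\rm (c)}.
\end{theorem}

Inequalities such as (a) are familiar as sufficient conditions for statements about
general tuples, see \cite{Wright,BGG}. The point of Theorem \ref{th-dense} is (e) and the
last sentence, which extend Kostov's theorem to all $G$ and all characteristics. We do not
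decide which non-regular elements lie in $X$, nor for which special eigenvalues the
solutions can be chosen irreducible.

\subsection{Notation}\label{subsec-notation}
Let $U$ be the unipotent radical of $B$, let $\nu=\dim U$ and $N=N_G(T)$, and let $l$ be the
length function of $W$. For a simple reflection $s=s_\alpha$, let
$T_s=\alpha^\vee(\kk^\times)$, and let $\ds\in N$ represent $s$ in the group generated by the
root subgroups $U_{\pm\alpha}$. A parabolic subgroup $P$ is \emph{standard} if $P\supset B$,
and its Levi subgroup $L$ is then taken to contain $T$. The projections $P\to L$ and
$P^r\to L^r$ are both denoted by $\pi_P$. The morphism $\kappa:G\to T/W$ sends an element to
the class of its semisimple part, so $\kappa=\kappa\circ\pi_P$ on $P$. Subgroups $H\subset G$
act on $G$ and on $G^r$ by conjugation, with orbits $H\cdot x$ and stabilizers $H_x$. All
varieties and groups are reduced, and $\dim\emptyset=-\infty$.

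We use the following known results, which hold in every characteristic. Here $C$ is a
conjugacy class in $G$, and $P$ is a parabolic subgroup with Levi subgroup $L$.

\smallskip
(F1) Each fiber of $\kappa$ consists of finitely many classes \cite{L76}. In particular,
$\overline{C}\cap L$, which contains $\pi_P(C\cap P)$, is a finite union of classes of $L$.

(F2) The regular elements are those whose class has the maximal dimension $2\nu$, and they
form a dense open set. Each of them lies in finitely many Borel subgroups, and each fiber of
$\kappa$ contains exactly one regular class \cite{St}.

(F3) If $t\in T$ and $\kappa(t)=\kappa(C)$, then $\dim(C\cap tU)=\half\dim C$. For unipotent
classes see \cite[II.10]{Spa}. The general case follows by applying this to $G_t^\circ$,
since each element of $tU$ is $U$-conjugate to one with semisimple part $t$.

(F4) For $y\in L$, one has $\dim(C\cap\pi_P^{-1}(y))\le\half(\dim C-\dim L\cdot y)$
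\cite[Proposition 1.2]{L84}. By (F1), the same bound holds for
$\overline{C}\cap\pi_P^{-1}(y)$.

(F5) If $y\in L^r$ is irreducible in $L$, then $G\cdot y$ is closed in $G^r$, and
$L_y^\circ=Z(L)^\circ$ \cite[\S16]{Ri}. Hence $Z(L)^\circ$ is a maximal torus of $G_y$.

\begin{remark}\label{re-red}
Let $P$ be standard. Since $G/P$ is complete, $G\cdot(M\cap P^r)$ is closed in $M$, so the
irreducible tuples form an open subset of $M$. Each tuple in $M\cap P^r$ is $P$-conjugate to
one with product in $tU$ for some $t\in T$, and by (F1) the elements $t$ that occur lie in
finitely many cosets of the torus $T\cap L'$. Thus $M$ contains an irreducible tuple
whenever $\dim\Sigma=\dim(T\cap G')$.
\end{remark}

\section{Proof of Theorem \ref{th-main}}\label{sec-proof}

\subsection{Two lemmas on dimension functions}\label{subsec-toric}
A function $f$ from a variety $Y$ to ${\mathbb Z}\cup\{-\infty\}$ is \emph{constructible} if it
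takes finitely many values and has constructible fibers. For such $f$, set
\[
\int_Y f=\max_{j\in{\mathbb Z}}\big(j+\dim f^{-1}(j)\big).
\]
The theorem on dimensions of fibers gives a Fubini rule: integrating $f$ along the fibers of
a morphism $Y\to Y_1$ yields a constructible function on $Y_1$ with the same integral.

Let ${\mathcal H}$ be the set of constructible functions on $G$ that are left and right
$U$-invariant. As $G=\bigsqcup_{n\in N}UnU$, they are determined by their values on $N$. The
convolution
\[
(\phi*\psi)(g)=\int_{hU\in G/U}\big(\phi(h)+\psi(h^{-1}g)\big)
\]
on ${\mathcal H}$ is associative by the Fubini rule, and it distributes over $\max$.

Let $Y$ be a $U$-variety with a morphism $m:Y\to G$ that is equivariant for conjugation by
$U$. Then $\phi_Y(g)=\dim m^{-1}(gU)$ defines an element $\phi_Y\in{\mathcal H}$. Given two such
pairs $(Y_1,m_1)$ and $(Y_2,m_2)$, map $Y_1\times Y_2$ to $G$ by the product $m_1m_2$. Projecting
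to $Y_1$ and then to $G/U$ gives
\begin{equation}\label{eq-product}
\phi_{Y_1\times Y_2}(g)=\int_{y\in Y_1}\phi_{Y_2}(m_1(y)^{-1}g)=(\phi_{Y_1}*\phi_{Y_2})(g).
\end{equation}

For a closed subset $A\subset N$, let $e_A\in{\mathcal H}$ be $0$ on $UAU$ and $-\infty$
elsewhere. Call $\phi\in{\mathcal H}$ \emph{toric} if it is the maximum of finitely many
functions $c+e_{nS}$, where $c\in{\mathbb Z}\cup\{-\infty\}$, $n\in N$, and $S$ is a subtorus of
$T$.

For $t\in T$, convolution with $e_t$ on either side is translation by $t$ on that side.
Likewise, convolution with $e_S$ is integration over the translates by $S$. Thus
\begin{equation}\label{eq-tori}
e_{nS_1}*e_{S}=\dim(S\cap S_1)+e_{nS_1S},\qquad e_S*e_{S_1n}=\dim(S\cap S_1)+e_{SS_1n}
\end{equation}
for subtori $S$ and $S_1$. If $n\in N$ represents $w$ and $s=s_\alpha$ is a simple reflection,
then
\begin{equation}\label{eq-Y}
e_n*e_{\ds}=\begin{cases} e_{n\ds} & \mbox{if } l(ws)>l(w),\\
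\max(1+e_{n\ds},\; e_{nT_s}) & \mbox{if } l(ws)<l(w).\end{cases}
\end{equation}
These are the relations of Yokonuma \cite{Yo}, with dimensions in place of cardinalities. The
first case is the uniqueness in the Bruhat decomposition. It reduces the second case to
$n=\ds^{-1}$, where the value at $g\in N$ is the dimension of
$\{u\in U_\alpha:\ds ug\in U\ds U\}$. By a computation in $SL_2$, this set is $U_\alpha$ if
$g=1$, is finite and non-empty if $g\in\ds^{-1}T_s$, and is empty otherwise.

\begin{lemma}\label{le-conv}
The convolution of two toric functions is toric.
\end{lemma}

\begin{proof}
By \eqref{eq-tori}, convolution on either side with $e_t$ or $e_S$ preserves toric functions.
Each $e_{nS}$ is a convolution of functions of the forms $e_{\ds}$, $e_t$ and $e_S$, so it
remains to see that $e_{nS}*e_{\ds}$ is toric. This follows from \eqref{eq-Y}, because
$e_{nS}=e_{nSn^{-1}}*e_n$.
\end{proof}

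For $w\in W$, consider the subtorus $S_w=\{h\,w(h)^{-1}:h\in T\}$. If $n$ represents $w$, then
$T\cdot n=S_wn$. (This is the source of the term ${\rm rk}(1-w)$ in the estimates for Borel
orbits in \cite[Theorem 5]{CCC} and \cite[Lemma 2.1]{Lu}.) Therefore every conjugacy class
$C$ satisfies
\begin{equation}\label{eq-inv}
\phi_C(hg)=\phi_C(g)\qquad\mbox{for } g\in BwB,\ h\in S_w.
\end{equation}

The proof of the next lemma uses cyclic shifts in $W$, which were applied to the
intersections $C\cap BwB$ in \cite{EG2,L11}. Here we also keep track of the torus part.

\begin{lemma}\label{le-class}
For every conjugacy class $C$ in $G$, the function $\phi_C$ is toric.
\end{lemma}

\begin{proof}
Let $\phi_w=\phi_{C\cap BwB}$, so that $\phi_C=\max_w\phi_w$. We show by induction on $l(w)$ that
$\phi_w$ is toric.

Suppose first that $w$ has minimal length in its conjugacy class in $W$. Let $P$ be the
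smallest standard parabolic subgroup containing $BwB$, with Levi subgroup $L$. By
\cite[\S\S3.1--3.2]{GP}, $w$ fixes no non-zero vector in the real span of the coroots of $L$.
Hence $S_w=T\cap L'$. By (F1), the image of $C\cap P$ in $L/L'$ is finite. So the
representatives $n$ of $w$ with $\phi_w(n)\neq-\infty$ lie in finitely many cosets of $S_w$,
and $\phi_w$ is constant on each coset by \eqref{eq-inv}. Thus $\phi_w$ is toric.

For the general case, put $\tau(\phi)=\int_C\phi$ for $\phi\in{\mathcal H}$. Then
$\tau(\phi*\psi)+\nu$ is the integral of $\phi(h_1)+\psi(h_2)$ over
$\{(h_1,h_2)\in G^2:h_1h_2\in C\}$. This set is symmetric in $h_1$ and $h_2$, so
$\tau(\phi*\psi)=\tau(\psi*\phi)$. Moreover, $\tau(e_n)=\phi_w(n)+l(w)$ when $n$ represents $w$,
since $UnU/U$ is a $U$-orbit of dimension $l(w)$.

Let $s$ be a simple reflection with $l(sw)<l(w)$, and let $n$ represent $w$. Then
$e_n=e_{\ds}*e_{\ds^{-1}n}$, so $\tau(e_n)=\tau(e_{\ds^{-1}n}*e_{\ds})$. By \eqref{eq-Y},
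\begin{align}
\phi_w(n)&=\phi_{sws}(\ds^{-1}n\ds)&&\mbox{if } l(sws)=l(w),\label{eq-shift}\\
\phi_w(n)&=\max\big(\phi_{sws}(\ds^{-1}n\ds),\,(\phi_{sw}*e_{T_s})(\ds^{-1}n)\big)-1
&&\mbox{if } l(sws)<l(w).\label{eq-drop}
\end{align}
Whenever $sws\neq w$ and $l(sws)=l(w)$, left multiplication by $s$ shortens one of $w$ and
$sws$. So by \eqref{eq-shift}, $\phi_w$ is toric if and only if $\phi_{sws}$ is. If $w$ does not
have minimal length in its class, then by \cite[Theorem 3.2.9]{GP} a sequence of such
length-preserving conjugations leads to the case where $l(sws)=l(w)-2$ for some $s$. There
\eqref{eq-drop}, \eqref{eq-tori} and the induction hypothesis show that $\phi_w$ is toric.
\end{proof}

Together with \eqref{eq-product} and (F3), the two lemmas give the following.

\begin{proposition}\label{pr-toric}
The function $\phi_M(g)=\dim\mu^{-1}(gU)$ is toric. In particular,
$\Sigma=\{t\in T:\phi_M(t)\neq-\infty\}$ is a finite union of cosets of subtori.
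\end{proposition}

For $GL_n$, a related role is played by the tori in A.~Mellit's cell decompositions of
character varieties \cite{Mellit}.

\subsection{An upper bound for $\phi_M$ on $T$}\label{subsec-bound}
The fibers of $\mu$ over the points of one class are isomorphic. So (F1) and (F3) give
\begin{equation}\label{eq-classes}
\phi_M(t)=\max_{C:\ \kappa(C)=\kappa(t)}\big(\dim\mu^{-1}(C)-\half\dim C\big),\qquad t\in T.
\end{equation}
In particular, $\phi_M|_T$ is $W$-invariant. Set
\[
\delta(M)=\max_{t\in T}\phi_M(t),\qquad o(M)=\max_{x\in M}\dim G\cdot x.
\]
By a \emph{Levi datum} for $M$ we mean a pair $(L,D)$, where $L$ is the Levi subgroup of a
standard parabolic subgroup, possibly $G$, and $D\subset\Mbar$ is a Cartesian product of $r$
conjugacy classes of $L$ that contains a tuple irreducible in $L$.

\begin{lemma}\label{le-delta}
There is a Levi datum $(L,D)$ for $M$ such that
\[
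\delta(M)\le\half(\dim M+\dim D)-\dim(B\cap L').
\]
\end{lemma}

\begin{proof}
We use induction on $\dim G$. Let $\Delta=\{t\in T:\phi_M(t)=\delta(M)\}$. This is a $W$-stable
finite union of cosets of subtori, and it is contained in one coset $a(T\cap G')$.

Suppose that $\Delta=a(T\cap G')$. Then $(G,M)$ is a Levi datum by Remark \ref{re-red}. The set
$X$ contains the regular elements of $\Delta$, so it is dense in $aG'$. For general
$t\in\Delta$, the fiber $\mu^{-1}(t)$ therefore has dimension $\dim M-\dim G'$, and
$tU=U\cdot t$. Hence $\delta(M)=\dim M-\dim G'+\nu=\dim M-\dim(B\cap G')$, as required.

Otherwise, let $bS$ be an irreducible component of $\Delta$. Then $S$ is a proper subtorus of
$T\cap G'$, so some character $\chi$ of $T$ is trivial on $S$ but not on $T\cap G'$. After moving
$bS$ and $\chi$ by an element of $W$, we may assume that $\chi$ is dominant. The stabilizer of
$\chi$ in $W$ is then the Weyl group $W_P$ of a standard parabolic subgroup $P\neq G$. Fix
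$t\in bS$ lying on no other component of $\Delta$. We claim that
\begin{equation}\label{eq-claim}
\dim\big(\mu^{-1}(tU)\cap P^r\big)=\delta(M).
\end{equation}

Sort the tuples in $M\setminus P^r$ by their first entry outside $P$. This writes
$M\setminus P^r$ as a finite union of $U$-varieties $Y=Y_1\times Y_2\times Y_3$, indexed by $j$,
$v\in W_P$ and $w\in W\setminus W_P$. Here $Y_1$ consists of the tuples in
$\prod_{i<j}(C_i\cap P)$ with product in $BvB$, while $Y_2=C_j\cap BwB$ and
$Y_3=\prod_{i>j}C_i$. Let $h\in S_w$. Since $\phi_{Y_1}$ is $-\infty$ outside $BvB$, we have
$e_{v(h)}*\phi_{Y_1}=\phi_{Y_1}*e_h$. By \eqref{eq-inv}, $e_h*\phi_{Y_2}=\phi_{Y_2}$. So
\eqref{eq-product} gives $e_{v(h)}*\phi_Y=\phi_Y$.

If $\phi_Y(t)=\delta(M)$, it follows that $v(S_w)t\subset\Delta$, and so $v(S_w)\subset S$ by the
choice of $t$. Then $\chi=v^{-1}\chi$ is trivial on $S_w$. This says that $w\chi=\chi$, contrary
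to $w\notin W_P$. Thus $\phi_Y(t)<\delta(M)$ for every $Y$, which proves \eqref{eq-claim}.

By (F1), $\pi_P(M\cap P^r)$ is a finite union of Cartesian products $E\subset\Mbar$ of classes
of the Levi subgroup $L_P$ of $P$. If $x\in P^r$ has product in $tU$, then $\pi_P(x)$ has product
in $t(U\cap L_P)$. So \eqref{eq-claim} and (F4) give
\[
\delta(M)\le\half(\dim M-\dim E)+\delta(E)
\]
for some $E$, where $\delta(E)$ is computed in $L_P$. A Levi datum for $E$ is also one for $M$,
and the induction hypothesis for $L_P$ and $E$ completes the proof.
\end{proof}

\begin{lemma}\label{le-orbit}
Every Levi datum $(L,D)$ for $M$ satisfies
\[
o(M)\le\half(\dim M-\dim D)+\dim(B\cap L')+\nu.
\]
\end{lemma}

\begin{proof}
Let $y\in D$ be irreducible in $L$, and let $F$ be the fiber through $y$ of the morphism
$\Mbar\to G^r/\!/G$. The variety $\Mbar$ is irreducible, and a general fiber contains an orbit
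of dimension $o(M)$. Hence $\dim F\ge o(M)$.

Let $x\in F$. The orbit $G\cdot y$ is closed by (F5), so it lies in the closure of $G\cdot x$. By
the Hilbert--Mumford theorem \cite[Theorem 1.4]{Kempf}, after conjugating $x$ there is a
cocharacter $\lambda$ of $G$ with $\lim_{c\to0}\lambda(c)\cdot x=y$. Then $\lambda$ fixes $y$. By
(F5), a further conjugation by $G_y$ makes $\lambda$ a cocharacter of $Z(L)^\circ$. The parabolic
subgroup $P_\lambda$ defined by $\lambda$ then contains a parabolic subgroup $Q$ with Levi
subgroup $L$. The unipotent radical of $P_\lambda$ lies in that of $Q$, so $x\in Q^r$ and
$\pi_Q(x)=y$.

Therefore $F$ is covered by the sets $G\cdot F_Q$, where $Q$ runs over the finitely many
parabolic subgroups with Levi subgroup $L$, and
\[
F_Q=\{x\in\Mbar\cap Q^r:\ \pi_Q(x)\in L\cdot y\}.
\]
By (F4), $\dim F_Q\le\dim L'+\half(\dim M-\dim D)$. As $F_Q$ is $Q$-stable,
$\dim G\cdot F_Q\le\dim F_Q+\dim G/Q$. Finally, $\dim L'+\dim G/Q=\dim(B\cap L')+\nu$.
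\end{proof}

Adding the inequalities of the two lemmas eliminates the Levi datum.

\begin{proposition}\label{pr-bound}
For every $t\in T$, one has $\dim\mu^{-1}(tU)\le\dim M+\nu-o(M)$.
\end{proposition}

\begin{corollary}\label{co-full}
If $o(M)=\dim G'$, and in particular if $M$ contains an irreducible tuple, then $\Sigma$ is a
whole coset of $T\cap G'$.
\end{corollary}

\begin{proof}
An irreducible tuple has an orbit of dimension $\dim G'$ by (F5). Since
$M=G\cdot\mu^{-1}(B)$, we have $\dim\mu^{-1}(B)\ge\dim M-\nu$. By Proposition \ref{pr-bound}, the
fibers $\mu^{-1}(tU)$ of the map $\mu^{-1}(B)\to\Sigma$ have dimension at most
$\dim M-\nu-\dim(T\cap G')$. So $\Sigma$ is dense in the coset of $T\cap G'$ that contains it,
and it is closed by Proposition \ref{pr-toric}.
\end{proof}

\subsection{Proof of Theorem \ref{th-main}}
Let $P$ and $L$ be as in the theorem, and put $S=T\cap L'$. We have $M=G\cdot(M\cap P^r)$. By
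(F1), there are a Cartesian product $D$ of classes of $L$ and an irreducible component $Y$ of
$M\cap\pi_P^{-1}(D)$ such that $G\cdot Y$ is dense in $M$. The connected group $P^r$, acting
entry by entry, preserves $Y$, so $\pi_P(Y)=D$.

The set $D$ contains a tuple irreducible in $L$. Otherwise $G\cdot Y$ would be covered by the
closed sets $G\cdot(M\cap Q^r)$ for standard $Q\subsetneq P$, and one of them would equal $M$,
against the choice of $P$. Corollary \ref{co-full}, applied to $L$ and $D$, gives
$\Sigma(D)=aS$ for some $a\in T$. Hence $\kappa\mu(Y)=\kappa(aS)$. This set is closed in $T/W$,
and $G\cdot Y$ is dense in $M$, so
\begin{equation}\label{eq-image}
\kappa(X)=\kappa(\overline{X})=\kappa(aS).
\end{equation}
This proves the formula for $\Sigma$.

Assume now that $X$ contains a regular element. We first show that
\begin{equation}\label{eq-o}
o(M)\ge2\nu+\dim S.
\end{equation}
Call $t\in aS$ general if every root of $G$ that is trivial on $t$ is trivial on $S$. Each of the
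following conditions holds on a non-empty open set of $x\in Y$: the element $g=\mu(x)$ is
regular; the tuple $\pi_P(x)$ is irreducible in $L$; the semisimple part of $\pi_P(g)$ is
$L$-conjugate to a general $t\in aS$. Choose $x$ satisfying all three, and conjugate it by $P$
so that $t$ is the semisimple part of $g$.

The element $g$ lies in $G_t^\circ$, in which $S$ is central because $t$ is general. Thus
$S\subset G_g^\circ$. By (F2), $g$ has finitely many fixed points in $G/P$, so
$G_g^\circ\subset P$. The homomorphism $G_g^\circ\to L/Z(L)$ induced by $\pi_P$ therefore has an
image of dimension at least $\dim S$. Its kernel contains $G_x^\circ$, by (F5) applied to
$\pi_P(x)$. Hence $\dim G_x\le\dim T-\dim S$, which gives \eqref{eq-o}.

Let $t_0\in\Sigma$ be arbitrary. By \eqref{eq-image}, the image of $\kappa\mu$ has dimension
$\dim S$, so its non-empty fiber over $\kappa(t_0)$ has dimension at least $\dim M-\dim S$. By
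(F1), some class $C\subset X$ with $\kappa(C)=\kappa(t_0)$ has
$\dim\mu^{-1}(C)\ge\dim M-\dim S$. Now \eqref{eq-classes}, Proposition \ref{pr-bound} and
\eqref{eq-o} give
\[
\dim M-\dim S-\half\dim C\ \le\ \phi_M(t_0)\ \le\ \dim M-\dim S-\nu .
\]
So $\dim C\ge2\nu$, and $C$ is the unique regular class over $\kappa(t_0)$. This completes the
proof of 2).

Finally, let $g_0\in\overline{X}$ be regular. As regularity is an open condition, $X$ contains a
regular element. By \eqref{eq-image} and 2), it contains $g_0$. This proves 1). \qed

\begin{remark}
Regularity cannot be dropped from 1). If $C_1$ and $C_2\neq C_1^{-1}$ are non-central classes in
$SL_2$, then $C_1C_2$ is dense and does not contain $1$. Proposition \ref{pr-bound} may be
compared with the dimension theorems for moment maps due to Crawley-Boevey \cite{CB1} for
quivers and to I.~Losev \cite{Losev} for affine Hamiltonian varieties in characteristic zero.
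The proof above uses no tangent spaces, so questions of separability do not arise.
\end{remark}

\section{Dense products}\label{sec-dense}

\subsection{Proof of Theorem \ref{th-dense}}
Computing the dimension of $\{(g,z)\in C_i\times G/P: gz=z\}$ through its two projections shows
that $\codim\,(G/P)^{g_i}=\dim C_i-\dim(C_i\cap P)$. So the inequality in (a) reads
\begin{equation}\label{eq-P}
\dim(M\cap P^r)+\dim G/P<\dim M.
\end{equation}
It implies that $G\cdot(M\cap P^r)\neq M$. Thus (a) implies (b), which implies (c) by (F5).

Assume (c). Then $\Sigma=a(T\cap G')$ by Corollary \ref{co-full}. The regular elements of this
coset lie in $X$, so Theorem \ref{th-main} gives (e). Clearly (e) implies (d), and (d) implies
(b) by Remark \ref{re-red}.

To deduce (a) from (c), let $P\neq G$ be any standard parabolic subgroup, with Levi subgroup $L$.
By Remark \ref{re-red} and Proposition \ref{pr-bound},
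\begin{align*}
\dim(M\cap P^r)-\dim P/B&\le\dim\big(\mu^{-1}(B)\cap P^r\big)\\
&\le\dim(T\cap L')+\dim M-\nu-\dim(T\cap G').
\end{align*}
As $\dim(T\cap L')<\dim(T\cap G')$, we obtain \eqref{eq-P} for every proper parabolic subgroup.
The five conditions are therefore equivalent.

Assume that they hold. Then \eqref{eq-fiber} follows from \eqref{eq-classes} and Proposition
\ref{pr-bound}. Let $t\in a(T\cap G')$ be regular, and let $F=\mu^{-1}(t)$, which is not empty.
Since $G_t^\circ=T$, a tuple in $F$ whose centralizer is infinite modulo the center lies in $L^r$
for one of the finitely many proper Levi subgroups $L\supset T$. By (F1), it is enough to show
that $\dim(F\cap D)<\dim F$ whenever $D\subset M$ is a Cartesian product of classes of such an
$L$.

Let $P^\pm=LV^\pm$ be opposite parabolic subgroups with unipotent radicals $V^\pm$. For
$y=(y_1,\ldots,y_r)\in D$, put $O^\pm(y)=\prod_iV^\pm\cdot y_i$. This is an irreducible subvariety of
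$M\cap\pi_{P^\pm}^{-1}(y)$, whose dimension $d^\pm$ does not depend on $y$. The multiplication map
$V^-_{y_i}\times L_{y_i}\times V^+_{y_i}\to G_{y_i}$ is injective, so
$d^++d^-+\dim D\ge\dim M$. On the other hand, \eqref{eq-P} for $P^-$ gives
$d^-+\dim D+\dim V^+<\dim M$. Hence $d^+>\dim V^+$. For $y\in F\cap D$, the map $\mu$ sends
$O^+(y)$ into $tV^+$, so its fiber $F\cap O^+(y)$ through $y$ has positive dimension. It follows
that $\dim F>\dim(F\cap D)$. \qed

\subsection{Two examples}

\begin{example}
Let $G$ be simple and adjoint, with $\kk$ of characteristic zero, and let $p\ge2$ and $q\ge3$ be
integers. The hyperbolic triangle group of type $(p,q,7)$ is realized over a number field, so it
provides elements of orders $p$ and $q$ that generate a dense subgroup of $PGL_2(\kk)$. Let $C_1$
and $C_2$ be the classes of their images under the principal embedding $PGL_2\to G$. The image of
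this embedding has finite centralizer, so condition (c) holds. Hence every regular element of
$G$ is the product of an element of order $p$ and an element of order $q$, taken from these two
fixed classes.
\end{example}

\begin{example}
Let $G$ be of type $E_8$, in any characteristic, and let $C$ be the class of root elements. Each
element of $C$ lies in a unique conjugate of a root subgroup, and these conjugates form a flag
variety of dimension $57$. Its $B$-orbits are those of the subgroups $U_\beta$. The orbit of
$U_\beta$ has dimension $29-\hgt\beta$ if $\beta>0$, and $28+\hgt(-\beta)$ if $\beta<0$. So for a
maximal standard parabolic subgroup $P$, the codimension of $C\cap P$ in $C$ is $30-h$, where $h$
is the largest Coxeter number of a simple factor of the Levi subgroup. In Bourbaki's numbering
the values are as follows.
\[
\begin{array}{c|cccccccc}
P&P_1&P_2&P_3&P_4&P_5&P_6&P_7&P_8\\ \hline
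\dim G/P&78&92&98&106&104&97&83&57\\
30-h&18&22&23&25&25&22&18&12
\end{array}
\]
Condition (a) holds for $r$ copies of $C$ exactly when $r\ge5$. Thus every regular element of
$E_8$ is a product of five root elements, and a general one is not a product of four.
\end{example}

\end{document}
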